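\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\tr}{tr}

\title{Global Prym--Torelli for triple coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

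\tableofcontents

\section{Introduction}

Torelli's theorem recovers a curve from its polarized Jacobian. Since Mumford's paper \cite{Mu2}, the same question has been asked for a covering of curves and its polarized Prym variety. For \'etale double coverings the answer is positive generically when the genus is at least 7 \cite{FS}. However, Donagi's tetragonal construction \cite{D} produces different coverings with the same Prym variety in arbitrarily large genus.

Ramification improves the situation. Following Ikeda's work on elliptic curves \cite{I}, Naranjo and Ortega \cite{NO} proved that every double covering with at least 6 branch points is determined by its Prym variety, and that this fails in every genus for 2 or 4 branch points (see also \cite{NR}). The global Torelli problem therefore has a complete answer in degree 2. In this paper we find the corresponding threshold in degree 3.

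\subsection{The Torelli problem for triple coverings}

We work over $\C$. A \emph{triple covering} is a map $\pi:Y\to C$ of degree 3 between smooth connected projective curves. We always assume that the genus $g$ of $C$ is at least 1. Let $b$ be the degree of the ramification divisor. It is even, and $Y$ has genus $g_Y=3g-2+b/2$. If $\pi$ is cyclic with $n$ branch points, then $b=2n$ and $n\neq1$.

\begin{definition}
The \emph{Prym variety} $(P,\lambda)$ of $\pi$ is the identity component $P$ of the kernel of $\Nm:JY\to JC$, with the polarization $\lambda:P\to\widehat P$ restricted from $JY$. An \emph{isomorphism} from $\pi:Y\to C$ to $\pi':Y'\to C'$ is an isomorphism $\psi:Y\to Y'$ that descends to an isomorphism $C\to C'$. The \emph{Prym map} sends the isomorphism class of $\pi$ to that of $(P,\lambda)$.
\end{definition}

Let us recall what is known. Faber \cite{F} studied cyclic triple coverings. In the \'etale case he showed that the Prym map has degree 16 for $g=4$ and that it is never injective (\cite[Lemma 9.1]{F}, which we quote after \cite[Remark 4.2]{BS}). Lange and Ortega studied the differential of the Prym map for ramified cyclic coverings \cite{LO1}, as well as non-cyclic \'etale triple coverings in genus 2 \cite{LO2}. \'Etale cyclic coverings of hyperelliptic curves are treated in \cite{BNOS} and \cite{S}. Recently, Bor\'owka and Shatsila \cite{BS} proved generic injectivity for \'etale cyclic coverings with $g\geq7$, and they pointed to global injectivity in degree greater than 2 as an open direction. The only global statement for ramified triple coverings that we know in the literature is in \cite{P1}. It concerns cyclic coverings with $(g,n)=(1,4)$, and it keeps the automorphism of order 3 as part of the data.

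\subsection{The threshold}

We begin with the positive result. It makes no generality assumption, and the coverings need not be Galois or simply branched.

\begin{theorem}\label{t1}
Let $\pi$ and $\pi'$ be triple coverings with the same invariants $g\geq1$ and $b\geq8$. Every isomorphism $(P,\lambda)\to(P',\lambda')$ of their Prym varieties is, up to sign, induced by an isomorphism from $\pi$ to $\pi'$.
\end{theorem}

The second theorem shows that the bound $b\geq 8$ cannot be lowered in any genus.

\begin{theorem}\label{t2}
Let $g\geq1$ and $n\in\{0,2,3\}$. There are cyclic triple coverings $Y_1\to C_1$ and $Y_2\to C_2$ of curves of genus $g$, each with $n$ branch points, such that their Prym varieties are isomorphic but $C_1\not\cong C_2$.
\end{theorem}

Non-injectivity for $n=0$ is Faber's result. We include this case because it costs no additional work. Together, the two theorems settle the global Torelli problem for cyclic triple coverings.

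\begin{corollary}
For every $g\geq1$, the Prym map for cyclic triple coverings of curves of genus $g$ with $n$ branch points is injective if and only if $n\geq4$.
\end{corollary}

\begin{remark}
Injectivity is meant on isomorphism classes, and we make no claim about the differential. We do not determine all fibers of the Prym map for $b\leq6$. The value $b=2$, which occurs only for non-cyclic coverings, is not covered by either theorem.
\end{remark}

The idea of recovering a covering from the base locus of the polarization is due to Naranjo and Ortega \cite{NO}. In degree 2 the base locus can be described because every semistable bundle of rank 2 and integral slope has a theta divisor \cite{R}. In degree 3 we need the following statement.

\begin{proposition}\label{rank3}
Let $C$ be a curve of genus $g\geq1$ and let $E$ be a semistable vector bundle on $C$ of rank $3$ and slope $g-1$. Then $H^0(C,E\otimes a)=0$ for general $a\in JC$.
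\end{proposition}

This was proved by Raynaud \cite{R} for $g=2$ and for the generic curve, and by Beauville \cite{B1} for $g=3$. For an arbitrary curve it is Conjecture 6.2 in \cite{B2}. Since Theorem \ref{t1} concerns all curves, we give a full proof.

\begin{remark}
The preprint \cite{P2} announces stable bundles of rank $3$ without theta divisor on bielliptic curves. That statement is incompatible with Proposition \ref{rank3}, and we make no use of it.
\end{remark}

\subsection{Plan of the paper}

In Section \ref{sec:2} we prove Proposition \ref{rank3}. In Section \ref{sec:3} we use it to describe the base locus of the polarization in terms of sums of copies of the Abel--Prym curve. In Section \ref{sec:4} we recover a curve from such a sum and deduce Theorem \ref{t1}. Section \ref{sec:5}, which is independent of the others, contains the proof of Theorem \ref{t2}.

\section{Theta divisors in rank 3}\label{sec:2}

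Throughout this section $J=JC$, and $\theta$ is the class of its principal polarization. To a bundle without theta divisor we will attach two endomorphisms of $J$. Their eigenvalues turn out to satisfy incompatible conditions.

\subsection{Symmetric endomorphisms}

We identify $J$ with $\widehat J$ by means of $\theta$. The class of a line bundle $H$ on $J$ then corresponds to an endomorphism $h=\phi_H$ fixed by the Rosati involution, and $\theta$ corresponds to $1$. Eigenvalues and traces refer to the action on the tangent space $T_0J\cong\C^g$, where $h$ is self-adjoint. We need the following standard facts (see \cite[Chapters 5 and 11]{BL}).
\begin{enumerate}
\item $H$ is ample if and only if $h>0$. If $H$ is effective, then $h\geq0$.
\item The degree of $H$ on an Abel--Jacobi curve $C\subset J$ is $\tr h$.
\item The eigenvalues of $h$ are algebraic integers. Every conjugate of an eigenvalue is an eigenvalue of the same multiplicity.
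\item If $h^2=h$, then $h=0$ or $h=1$.
\end{enumerate}
Fact (3) holds because the characteristic polynomial of $h$ on $H_1(J,\Z)$ is the square of the one on $T_0J$. Fact (4) holds because any other symmetric idempotent splits $(J,\theta)$ as a product, while the theta divisor of a Jacobian is irreducible.

\begin{lemma}\label{eigen}
Let $h$ be a symmetric endomorphism of $J$ with $0<h<3$ and $\tr h^{-1}\leq g-1$. Then $h=2$.
\end{lemma}

\begin{proof}
The symmetric endomorphism $u=h(3-h)-1$ has its eigenvalues in the interval $(-1,5/4]$. On this interval $|x^3-x|\leq45/64<1$. By (3), every eigenvalue of $u^3-u$ is an algebraic integer whose conjugates all have absolute value less than 1, so it is zero. Hence the eigenvalues of $u$ lie in $\{0,1\}$, and (4) gives $u=0$ or $u=1$.

If $u=0$, then $h^2-3h+1=0$. By (3), the eigenvalues $(3\pm\sqrt5)/2$ have equal multiplicities, so $\tr h^{-1}=3g/2$. This is excluded by assumption. If $u=1$, then $h-1$ is idempotent, so $h=1$ or $h=2$. For $h=1$ we would have $\tr h^{-1}=g$.
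\end{proof}

\subsection{Picard sheaves}

Let $\cP$ be the Poincar\'e bundle on $C\times J$, normalized to be trivial on $\{x_0\}\times J$, and put $\cP_x=\cP|_{\{x\}\times J}$. Up to sign, $x\mapsto\cP_x$ is an Abel--Jacobi embedding $\iota:C\to\widehat J=J$. Denote the two projections of $C\times J$ by $p_C$ and $p_J$. For a vector bundle $F$ on $C$ put
\[
R(F)=p_{J*}(p_C^*F\otimes\cP).
\]
This sheaf is torsion-free, and its fiber at a general point $a$ is $H^0(C,F\otimes a)$. The bundles $\cW$ in the next proof generalize those introduced by Raynaud \cite{R} for multiples of $\theta$.

\begin{lemma}\label{trace}
Let $F$ be semistable of slope $\mu$ and suppose that $R(F)\neq0$. Then $H=(\det R(F))^{-1}$ is ample, and $h=\phi_H$ satisfies $\tr h^{-1}\leq\mu$.
\end{lemma}

\begin{proof}
Let $m$ be the rank of $R=R(F)$, and let $J^\circ$ be the open set where $R$ is locally free. Its complement has codimension at least 2. On $C^m\times J^\circ$, we compose the antisymmetrization $\det R\to R^{\otimes m}$ with the $m$ evaluation maps. This gives a section of
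\[
H\otimes\bigotimes_{i=1}^m{\rm pr}_i^*(p_C^*F\otimes\cP),
\]
where ${\rm pr}_i:C^m\times J\to C\times J$ is the $i$-th projection. The section is non-zero, because over a general $a\in J$ it is the inclusion
\[
\textstyle\bigwedge^mH^0(F\otimes a)\subset H^0(F\otimes a)^{\otimes m}=H^0\big(C^m,(F\otimes a)^{\boxtimes m}\big).
\]
By Hartogs' theorem it extends to $C^m\times J$. Let us fix general points $x_2,\dots,x_m$ and take a non-zero component of the restriction to $C\times\{(x_2,\dots,x_m)\}\times J$. We get
\begin{equation}\label{section}
H^0(C\times J,\ p_C^*F\otimes\cP\otimes p_J^*H')\neq0,\qquad H'=H\otimes\cP_{x_2}\otimes\cdots\otimes\cP_{x_m}.
\end{equation}
Note that $H'$ has the same class as $H$.

By \eqref{section}, $H'\otimes\cP_x$ is effective for general $x$, and hence for all $x\in C$. Let $B$ be the identity component of $\ker h$. An effective line bundle of class $h$ is trivial on $B$. Therefore $\cP_x\otimes\cP_y^{-1}$ is trivial on $B$ for all $x,y\in C$. These bundles generate $\widehat J$, and $\widehat J\to\widehat B$ is surjective, so $B=0$. Since $h\geq0$, it follows that $H$ is ample.

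Now $\cW=p_{C*}(\cP\otimes p_J^*H')$ is the pullback by $\iota$ of the Fourier--Mukai transform $\widehat{H'}$, which is a vector bundle. By \cite[Proposition 3.11]{Muk}, $h^*\widehat{H'}$ is a direct sum of copies of $(H')^{-1}$. This has two consequences. First, $\cW$ becomes a sum of copies of one line bundle on a finite \'etale covering of $C$, so it is semistable. Second, if $\delta$ is the rational symmetric endomorphism corresponding to $c_1(\widehat{H'})/{\rm rk}\,\widehat{H'}$, then $h\delta h=-h$. Thus $\delta=-h^{-1}$, and by (2) the slope of $\cW$ is $-\tr h^{-1}$.

Finally, \eqref{section} provides a non-zero map $\cW^\vee\to F$ of semistable bundles. Comparing slopes gives $\tr h^{-1}\leq\mu$.
\end{proof}

\subsection{Proof of Proposition \ref{rank3}}

Suppose that $R(E)\neq0$. The bundle $E'=K_C\otimes E^\vee$ is also semistable of slope $g-1$. By Riemann--Roch and Serre duality, $R(E')\neq0$. Let $h_1$ and $h_2$ be the endomorphisms that Lemma \ref{trace} attaches to $E$ and $E'$.

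The derived direct image of $p_C^*E\otimes\cP$ under $p_J$ is represented by a map $V^0\to V^1$ of vector bundles on $J$. Its kernel is $R(E)$, and we denote its cokernel by $R^1$. The Grothendieck--Riemann--Roch formula gives
\[
c_1(R^1)-c_1(R(E))=3\theta.
\]
By relative duality, the kernel of the transposed map is $(R^1)^\vee\cong(-1)^*R(E')$. Since $(-1)^*$ acts trivially on classes of line bundles, $c_1(R^1)$ is the sum of $-c_1(R(E'))$ and the first Chern class of the torsion of $R^1$. The latter is effective or zero. Therefore
\[
h_1+h_2\leq3.
\]
Both $h_i$ are positive, so $0<h_i<3$, and both satisfy $\tr h_i^{-1}\leq g-1$. Lemma \ref{eigen} gives $h_1=h_2=2$, which contradicts the inequality above. \qed

\section{The base locus of the polarization}\label{sec:3}

Let $\pi:Y\to C$ be a triple covering with $b\geq8$. We keep the notation $J=JC$ and put
\begin{equation}\label{numbers}
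k=\frac b2-3\geq1,\qquad p=\dim P=g_Y-g=2g+1+k.
\end{equation}
We will compute the base locus of a line bundle representing $\lambda$. The argument follows the one for double coverings in \cite{NO}.

\subsection{The Abel--Prym curve}

Since $\pi$ is ramified and of prime degree, it does not factor through a non-trivial \'etale covering of $C$. Hence $\pi^*:J\to JY$ is injective \cite[Proposition 11.4.3]{BL}. Dually, $\ker\Nm$ is connected, and $\Nm$ identifies $JY/P$ with $J$.

The abelian subvarieties $P$ and $\pi^*J$ are complementary in $JY$. Let $q:JY\to\widehat P$ be the dual of the inclusion of $P$. Then
\[
JY=P+\pi^*J,\qquad\ker q=\pi^*J,\qquad q|_P=\lambda.
\]
Fix $y_0\in Y$, and let $X\subset\widehat P$ be the image of the map $y\mapsto q(y-y_0)$. It is an irreducible curve that \emph{generates} $\widehat P$, i.e., it lies in no translate of a proper abelian subvariety. We write $kX=X+\cdots+X$ for the sum of $k$ copies of $X$.

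\begin{lemma}\label{birational}
The map $Y\to X$ is birational.
\end{lemma}

\begin{proof}
The normalization of $X$ has genus at least $p$. If the map had degree at least 2, the Riemann--Hurwitz formula would give $p+g-1\geq2(p-1)$, that is, $p\leq g+1$. This contradicts \eqref{numbers}.
\end{proof}

\subsection{Base points and unstable direct images}

Fix $\xi_0\in\Pic^{g_Y-1}(Y)$ and put
\[
\Theta=\{\eta\in JY\ |\ H^0(Y,\xi_0\otimes\eta)\neq0\},\qquad L=\O(\Theta)|_P.
\]
The next lemma is well known (cf.\ \cite{Mu2}, \cite{BNR}).

\begin{lemma}\label{span}
A point $\eta\in P$ lies in $\Bs|L|$ if and only if $\eta+\pi^*J\subset\Theta$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be an equation of $\Theta$. Since $q(\pi^*a)=0$, the restriction to $P$ of the translate of $\vartheta$ by $\pi^*a$ is a section of $L$, defined up to a scalar. Let $V\subset H^0(P,L)$ be the span of these sections for all $a\in J$. It is non-zero because $JY=P+\pi^*J$. Translation by an element of $\ker\lambda=P\cap\pi^*J$ permutes the sections up to scalars, so $V$ is stable under the theta group of $L$. That group acts irreducibly on $H^0(P,L)$ \cite[\S1, Theorem 2]{Mu1}. Hence $V=H^0(P,L)$.
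\end{proof}

\begin{lemma}\label{base}
The set $\lambda(\Bs|L|)\subset\widehat P$ is the union of a translate of $kX$ and a translate of $-kX$.
\end{lemma}

\begin{proof}
Consider the set
\[
T=\{\xi\in\Pic^{g_Y-1}(Y)\ |\ H^0(Y,\xi\otimes\pi^*a)\neq0\ \text{ for all }a\in J\}.
\]
It is invariant under $\pi^*J$. By Lemma \ref{span} we have $\Bs|L|=(T-\xi_0)\cap P$, and therefore $\lambda(\Bs|L|)=q(T-\xi_0)$.

For $\xi\in\Pic^{g_Y-1}(Y)$, the bundle $E=\pi_*\xi$ has rank 3 and $\chi(E)=0$, so its slope is $g-1$. Moreover, $H^0(Y,\xi\otimes\pi^*a)=H^0(C,E\otimes a)$. If $E$ is semistable, then $\xi\notin T$ by Proposition \ref{rank3}. Otherwise $E$ has a subbundle with positive Euler characteristic, and $\xi\in T$.

A destabilizing subbundle has rank 1 or 2. In the first case $E$ contains a line bundle of degree at least $g$. In the second case $E$ has a quotient line bundle of degree at most $g-2$. Equivalently,
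\[
K_C\otimes E^\vee=\pi_*(K_Y\otimes\xi^{-1})
\]
contains a line bundle of degree at least $g$. Hence $T=T_0\cup(K_Y-T_0)$, where $T_0$ consists of the $\xi$ that admit a non-zero map $N\to\pi_*\xi$ for some $N\in\Pic^g(C)$.

By adjunction, $\xi\in T_0$ if and only if $\xi=\pi^*N\otimes\O(D)$, where $N\in\Pic^g(C)$ and $D$ is an effective divisor of degree $g_Y-1-3g=k$. Thus $q(T_0-\xi_0)$ is a translate of $kX$.
\end{proof}

\section{Reconstruction of the covering}\label{sec:4}

We now pass from $kX$ to $X$, and from $X$ to $\pi$.

\subsection{Sums of curves}

The following lemma is a variant, for an arbitrary abelian variety, of Martens' extension of the Torelli theorem \cite{Ma}. The proof is local, in the spirit of Lie's theory of translation manifolds.

\begin{lemma}\label{sums}
Let $X$ and $X'$ be irreducible curves generating an abelian variety $A$ of dimension $p$, and let $1\leq k\leq p-2$. If $kX'$ is a translate of $kX$, then $X'$ is a translate of $X$.
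\end{lemma}

\begin{proof}
We may assume that $k\geq2$ and, after translating $X'$, that $kX=kX'=:W$. We lift local parametrizations of curves in $A$ to the universal cover $\C^p$.

Let $\alpha(t)$ parametrize a smooth germ of $X$. Since $X$ generates $A$, the vectors $\dot\alpha(t)$ lie in no fixed hyperplane. If $U\subset\C^p$ is a subspace of codimension at least 2, then $\dot\alpha(t)$ and $\ddot\alpha(t)$ are independent modulo $U$ for general $t$. Indeed, otherwise $\dot\alpha$ would have constant direction modulo $U$, and so it would lie in a hyperplane. We apply these two observations to the points one at a time, using $k+2\leq p$. It follows that at a general point of $X^k$, with local parametrizations $\alpha_1(t_1),\dots,\alpha_k(t_k)$,
\begin{equation}\label{independent}
\dot\alpha_1,\dots,\dot\alpha_k,\ \ddot\alpha_i,\ \ddot\alpha_j\quad\text{are linearly independent for all } i\neq j.
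\end{equation}
In particular, the addition map $X^k\to W$ is generically finite. The same holds for $X'$.

Near a general point of $W$ we thus have two systems of coordinates $(t_i)$ and $(s_i)$. They are related by
\[
\alpha_1(t_1)+\cdots+\alpha_k(t_k)=\beta_1(s_1)+\cdots+\beta_k(s_k),
\]
where the $\beta_i$ parametrize smooth germs of $X'$ and \eqref{independent} holds. The vector $\dot\beta_1$ is tangent to $W$, so
\[
\dot\beta_1(s_1)=\sum_{i=1}^kc_i(t)\,\dot\alpha_i(t_i)
\]
with holomorphic functions $c_i$. Differentiating with respect to $t_i$ we get
\[
\frac{\partial s_1}{\partial t_i}\,\ddot\beta_1\equiv c_i\,\ddot\alpha_i\quad\bmod\langle\dot\alpha_1,\dots,\dot\alpha_k\rangle.
\]
By \eqref{independent}, at each point only one of the $c_i$ is non-zero. After shrinking the neighborhood, its index $i$ is constant.

Hence the $s_1$-coordinate curves and the $t_i$-coordinate curves are integral curves of the same line field, and they coincide. The former are translates of a germ of $X'$ and the latter are translates of a germ of $X$. Since both curves are irreducible, the lemma follows.
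\end{proof}

\subsection{Proof of Theorem \ref{t1}}

Let $f:(P,\lambda)\to(P',\lambda')$ be an isomorphism. We use primes for the objects attached to $\pi'$. Put $\varphi=\widehat f^{-1}:\widehat P\to\widehat{P'}$, so that $\varphi\lambda=\lambda'f$.

Ample line bundles of the same class are translates of each other. Hence $f(\Bs|L|)$ is a translate of $\Bs|L'|$. The sets $kX$ and $kX'$ are irreducible of dimension $k$, so Lemma \ref{base} shows that $\varphi(kX)$ is a translate of $kX'$ or of $-kX'$. Replacing $f$ by $-f$ if necessary, we may assume the first possibility. By \eqref{numbers} we have $k\leq p-3$. Lemma \ref{sums} now implies that $\varphi(X)$ is a translate of $X'$.

By Lemma \ref{birational}, $Y$ and $Y'$ are the normalizations of $X$ and $X'$. We obtain an isomorphism $\psi:Y\to Y'$ such that
\[
q'\circ\psi_*=\varphi\circ q.
\]
In particular, $\psi_*$ maps $\ker q=\pi^*JC$ onto $\ker q'=\pi'^*JC'$. It preserves the principal polarizations, so it also maps $P$ onto $P'$. On $P$ we have $\lambda'\psi_*=\varphi\lambda=\lambda'f$. Since $\lambda'$ is an isogeny, $\psi_*|_P=f$.

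It remains to check that $\psi$ descends. The map $\psi_*$ induces an isomorphism
\[
JC=JY/P\longrightarrow JY'/P'=JC',\qquad\pi(y)-\pi(y_0)\mapsto\pi'\psi(y)-\pi'\psi(y_0).
\]
Because $g\geq1$, the Abel--Jacobi maps of $C$ and $C'$ are embeddings. So this isomorphism restricts to an isomorphism $\overline\psi:C\to C'$ with $\overline\psi\circ\pi=\pi'\circ\psi$. \qed

\section{Cyclic coverings with at most three branch points}\label{sec:5}

In this section we prove Theorem \ref{t2}. Donagi's construction \cite{D} can be viewed as a comparison of the sublattices of type $A_1^4$ in the root lattice $D_4$. We compare in a similar way two sublattices of type $A_2^3$ in $E_6$.

\subsection{The lattice of the Prym variety}

Let $\pi:Y\to C$ be a cyclic triple covering with $n$ branch points and deck transformation $\sigma$. Its Prym variety is determined by the lattice
\[
\Lambda=\{v\in H^1(Y,\Z)\ |\ (1+\sigma+\sigma^2)v=0\},
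\]
together with the Hodge structure and the cup product.

Let $C^\circ\subset C$ be the complement of the branch points and put $Y^\circ=\pi^{-1}(C^\circ)$. Let $\cA\subset\pi_*\Z$ be the kernel of $1+\sigma+\sigma^2$. Its stalks at the branch points vanish, and on $C^\circ$ the trace map gives an exact sequence
\begin{equation}\label{trace-seq}
0\to\cA\to\pi_*\Z\to\Z\to0.
\end{equation}
The local monodromies of $\cA$ do not have the eigenvalue 1. Hence
\[
\Lambda\otimes\Q=H^1(C,\cA\otimes\Q)=H^1(C^\circ,\cA\otimes\Q).
\]

\begin{lemma}\label{lattice}
Inside $\Lambda\otimes\Q$, we have the following.
\begin{itemize}
\item[a)] $\Lambda$ is the image of $H^1(C^\circ,\cA)$.
\item[b)] If $n=0$ or $n=2$, then $\Lambda$ is also the image of $H^1(C,\cA)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{trace-seq}, the image of $H^1(C^\circ,\cA)$ in $H^1(Y^\circ,\Z)$ is the kernel of the trace, which is the kernel of $1+\sigma+\sigma^2$. Since $\sigma$ fixes the punctures, a class in this kernel has zero residues, so it comes from $H^1(Y,\Z)$. This proves a), and also b) for $n=0$.

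Suppose that $n=2$. By Poincar\'e duality, $H^1(C,\cA)=H^1_c(C^\circ,\cA)=H_1(C^\circ,\cA)$. By \eqref{trace-seq}, this group maps onto the kernel of $\pi_*:H_1(Y^\circ,\Z)\to H_1(C^\circ,\Z)$. So we have to lift every $v\in\Lambda\subset H_1(Y,\Z)$ to that kernel.

Take any lift $\tilde v\in H_1(Y^\circ,\Z)$. The class $\pi_*\tilde v$ vanishes in $H_1(C,\Z)$, so it equals $m\gamma$, where $\gamma$ is a small loop around one of the two branch points. The character $H_1(C^\circ,\Z)\to\Z/3\Z$ that defines the covering vanishes on $\pi_*\tilde v$ but not on $\gamma$. Hence 3 divides $m$. Since $3\gamma$ is the image of a small loop around a puncture of $Y^\circ$, we can correct $\tilde v$ by a multiple of that loop.
\end{proof}

\subsection{Two frames in the lattice \texorpdfstring{$E_6$}{E6}}

Let $\omega=\exp(2\pi\sqrt{-1}/3)$ and $\mu_3=\langle\omega\rangle$. We equip $\C^3$ with its standard Hermitian form and consider two orthonormal bases: the standard basis $e_1,e_2,e_3$ and
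\[
f_m=\frac1{\sqrt{-3}}\,(1,\omega^m,\omega^{2m}),\qquad m=0,1,2.
\]
They define two sets of nine vectors,
\[
\Omega_1=\mu_3\cdot\{e_1,e_2,e_3\},\qquad\Omega_2=\mu_3\cdot\{f_0,f_1,f_2\}.
\]
Note that $\Omega_2$ consists of the vectors $(\omega^{a_1},\omega^{a_2},\omega^{a_3})/\sqrt{-3}$ with $a_1+a_2+a_3\equiv0\bmod3$. Let $M_i$ be the $\Z$-span of $\Omega_i$ and put $M=M_1+M_2$. For the real form $2\,{\rm Re}\langle\ ,\ \rangle$, each $M_i$ has type $A_2^3$ and $M$ has type $E_6$.

Let $G$ be the group of monomial matrices whose non-zero entries lie in $\mu_3$ and have product 1. It contains the scalar $\omega$, and it acts transitively on $\Omega_1$ and on $\Omega_2$. Let $s$ and $s''$ be the permutation matrices of $(12)$ and $(23)$, and put
\[
d={\rm diag}(\omega,\omega^2,1),\qquad s'=sd=dsd^{-1},\qquad t=s''s.
\]
We call the conjugates of $s$ in $G$ \emph{reflections}. The group $G$ is generated by the reflections $s,s',s''$.

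\begin{lemma}\label{frames}
For $i=1,2$, the following statements hold.
\begin{itemize}
\item[a)] $M/M_i\cong\Z/3\Z$, and $G$ acts trivially on this group.
\item[b)] Every reflection fixes a vector of $M\setminus M_i$. Moreover, $t$ fixes a vector of $M\setminus M_1$, and $d$ fixes a vector of $M\setminus M_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $(\omega-1)/\sqrt{-3}\in\Z[\omega]$, all vectors of $\Omega_2$ are congruent to $f_0$ modulo $M_1$. Also $f_0\notin M_1$ and $3f_0\in M_1$. So $M_1$ has index 3 in $M$. The lattice $M_2$ has the same covolume as $M_1$, so it has index 3 as well, and it does not contain $M_1$. By transitivity, no vector of $\Omega_1$ lies in $M_2$.

Now $s''$ fixes both $e_1$ and $f_0$, the element $t$ fixes $f_0$, and $d$ fixes $e_3$. This gives b). It follows that the reflections, and hence all elements of $G$, act trivially on $M/M_i$.
\end{proof}

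\subsection{Construction of the coverings}

Fix $g\geq1$ and $n\in\{0,2,3\}$, and take the corresponding sequence in Table \ref{tuples}. Its entries generate $G$. Their product is 1, because $ss'=d$, $ss''t=1$ and $(ds'')^2=\omega^2$.

\begin{table}[h]\centering
\caption{Local monodromies}\label{tuples}
\begin{tabular}{|c|l|c|}
\hline
$n$&Sequence&Reflections\\
\hline
0&$s,\,s',\,s',\,s$, then $2g$ copies of $s''$&$2g+4$\\
\hline
2&$s,\,s',\,d^{-1},\,s,\,s'',\,t$, then $2g-2$ copies of $s''$&$2g+2$\\
\hline
3&$s,\,s',\,s'',\,s,\,s',\,s'',\,\omega$, then $2g-2$ copies of $s''$&$2g+4$\\
\hline
\end{tabular}
\end{table}

Choose a finite set $S\subset\P^1$ with one point for each entry, and let $j:U=\P^1\setminus S\to\P^1$ be the inclusion. Using a standard system of loops, the sequence defines a surjection $\pi_1(U)\to G$. The $G$-set $\Omega_i$ then gives a smooth connected curve $Y_i$ of degree 9 over $\P^1$, on which $\mu_3$ acts. We get towers of triple coverings
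\[
Y_i\xrightarrow{\ \pi_i\ }C_i=Y_i/\mu_3\xrightarrow{\ \rho_i\ }\P^1,\qquad i=1,2,
\]
with $\pi_i$ cyclic.

The ramification is listed in Table \ref{ramification}. To verify it, note that $s''$ exchanges $e_2$ with $e_3$ and $f_1$ with $f_2$. The element $d$ is diagonal in the first basis and permutes the lines of the second basis cyclically. The same holds for $t$ with the two bases exchanged, and both elements have eigenvalues $1,\omega,\omega^2$.

\begin{table}[h]\centering
\caption{Ramification over a point of $S$}\label{ramification}
\begin{tabular}{|c|c|c|c|c|}
\hline
Monodromy&Type of $\rho_1$&Branch points of $\pi_1$&Type of $\rho_2$&Branch points of $\pi_2$\\
\hline
reflection&$(2,1)$&0&$(2,1)$&0\\
\hline
$d^{-1}$&$(1,1,1)$&2&$(3)$&0\\
\hline
$t$&$(3)$&0&$(1,1,1)$&2\\
\hline
$\omega$&$(1,1,1)$&3&$(1,1,1)$&3\\
\hline
\end{tabular}
\end{table}

In every case the ramification divisor of $\rho_i$ has degree $2g+4$. Hence $C_i$ has genus $g$, and $\pi_i$ has $n$ branch points.

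\begin{lemma}\label{same-prym}
The Prym varieties of $\pi_1$ and $\pi_2$ are isomorphic as polarized abelian varieties.
\end{lemma}

\begin{proof}
Let $\cA_i$ and $\Lambda_i$ be the sheaf and the lattice attached to $\pi_i$. We regard $G$-modules as local systems on $U$. Consider the lattice of functions $u:\Omega_i\to\Z$ whose sum on each $\mu_3$-orbit is zero, with the standard inner product. The map
\[
u\mapsto\frac1{\sqrt{-3}}\sum_{x\in\Omega_i}u(x)\,x
\]
is a $G$-equivariant isometry from this lattice onto $M_i$. Therefore $\rho_{i*}\cA_i=j_*M_i$, and we obtain
\begin{equation}\label{rational}
\Lambda_1\otimes\Q=H^1(\P^1,j_*M\otimes\Q)=\Lambda_2\otimes\Q.
\end{equation}
This identification is induced by a $G$-equivariant map $\Q^{\Omega_1}\to\Q^{\Omega_2}$ which is zero on the $\mu_3$-invariant functions and is an isometry between their orthogonal complements. Such a map is a rational combination of the correspondences given by the components of $Y_1\times_{\P^1}Y_2$, so \eqref{rational} preserves the Hodge structures. The transposed correspondence induces the inverse map, so \eqref{rational} also preserves the cup products.

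It remains to prove that $\Lambda_1=\Lambda_2$. We have exact sequences
\[
0\to j_*M_i\to j_*M\to\cQ_i\to0.
\]
By Lemma \ref{frames} a), $\cQ_i$ is a subsheaf of the constant sheaf $\Z/3\Z$, and it agrees with that sheaf on $U$. Its stalk at a point of $S$ is non-zero exactly when the local monodromy fixes a vector of $M\setminus M_i$.

\emph{Case 1: $n=0$ or $n=2$.} By Lemma \ref{frames} b), at most one stalk of $\cQ_i$ vanishes. So $H^1(\P^1,\cQ_i)$ is either $H^1(\P^1,\Z/3\Z)$ or $H^1_c(\C,\Z/3\Z)$, and both groups are zero. Hence $H^1(C_i,\cA_i)\to H^1(\P^1,j_*M)$ is surjective. By Lemma \ref{lattice} b), $\Lambda_i$ is the image of $H^1(\P^1,j_*M)$ in \eqref{rational}. This image does not depend on $i$.

\emph{Case 2: $n=3$.} Place the point with monodromy $\omega$ at infinity, so that $C_i^\circ=\rho_i^{-1}(\C)$. On $\C$ the sheaf $\cQ_i$ is constant, and $H^1(\C,\cQ_i)=0$. Hence $H^1(C_i^\circ,\cA_i)\to H^1(\C,j_*M)$ is surjective. By Lemma \ref{lattice} a), $\Lambda_i$ is the image of $H^1(\C,j_*M)$. Again it does not depend on $i$.
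\end{proof}

\subsection{Proof of Theorem \ref{t2}}

In view of Lemma \ref{same-prym}, it is enough to choose $S$ so that $C_1\not\cong C_2$. Put the first two points of $S$ at $z=\pm2\epsilon^3$, where $\epsilon>0$ is small. Keep the other points fixed, outside the closed disc $D=\{|z|\leq1\}$. The two coverings of $\P^1\setminus D$ are then independent of $\epsilon$. Over $D$ they are determined by the pair $(s,s')$.

The product $ss'=d$ acts on $\Omega_2/\mu_3$ as a 3-cycle, so $s$ and $s'$ act there as different transpositions. Up to isomorphism there is only one such covering of $D$ with the given branch points. Hence $C_2$ is given over $D$ by
\[
z=y^3-3\epsilon^2y.
\]
This curve is still smooth at $\epsilon=0$. As $\epsilon\to0$, the curve $C_2$ therefore converges to a smooth curve of genus $g$.

On the other hand, $s$ and $s'$ act on $\Omega_1/\mu_3$ as the same transposition. Over $D$, the curve $C_1$ is the disjoint union of a disc and the annulus
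\[
y^2=z^2-4\epsilon^6,
\]
which acquires a node at $\epsilon=0$. The remaining entries of each sequence in Table \ref{tuples} include $s$ and $s''$, so $\rho_1^{-1}(\P^1\setminus D)$ is connected. Thus $C_1$ degenerates to an irreducible nodal curve, and it leaves every compact subset of the moduli space of smooth curves of genus $g$. It follows that $C_1\not\cong C_2$ for all sufficiently small $\epsilon>0$. \qed

\begin{thebibliography}{BNOS}

\bibitem{B1} Beauville, Arnaud:
\emph{Vector bundles and theta functions on curves of genus 2 and 3.}
Amer. J. Math. 128 (2006), 607--618.

\bibitem{B2} Beauville, Arnaud:
\emph{Vector bundles on curves and theta functions.}
Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. 45 (2006), 145--156. arXiv:math/0502179.

\bibitem{BNR} Beauville, Arnaud; Narasimhan, M. S.; Ramanan, S.:
\emph{Spectral curves and the generalised theta divisor.}
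J. Reine Angew. Math. 398 (1989), 169--179.

\bibitem{BL} Birkenhake, Christina; Lange, Herbert:
\emph{Complex abelian varieties.}
Second edition, Grundlehren Math. Wiss. 302, Springer, Berlin, 2004.

\bibitem{BNOS} Bor\'owka, Pawe{\l}; Naranjo, Juan Carlos; Ortega, Angela; Shatsila, Anatoli:
\emph{Finiteness and injectivity of Prym maps for cyclic coverings.}
Preprint arXiv:2510.01330.

\bibitem{BS} Bor\'owka, Pawe{\l}; Shatsila, Anatoli:
\emph{Generic Prym--Torelli theorem for cyclic coverings.}
Preprint arXiv:2611.40838.

\bibitem{D} Donagi, Ron:
\emph{The tetragonal construction.}
Bull. Amer. Math. Soc. (N.S.) 4 (1981), 181--185.

\bibitem{F} Faber, Carel:
\emph{Prym varieties of triple cyclic covers.}
Math. Z. 199 (1988), 61--79.

\bibitem{FS} Friedman, Robert; Smith, Roy:
\emph{The generic Torelli theorem for the Prym map.}
Invent. Math. 67 (1982), 473--490.

\bibitem{I} Ikeda, Atsushi:
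\emph{Global Prym--Torelli theorem for double coverings of elliptic curves.}
Algebr. Geom. 7 (2020), 544--560.

\bibitem{LO1} Lange, Herbert; Ortega, Angela:
\emph{Prym varieties of cyclic coverings.}
Geom. Dedicata 150 (2011), 391--403.

\bibitem{LO2} Lange, Herbert; Ortega, Angela:
\emph{Prym varieties of triple coverings.}
Int. Math. Res. Not. 2011, no. 22, 5045--5075.

\bibitem{Ma} Martens, Henrik H.:
\emph{An extended Torelli theorem.}
Amer. J. Math. 87 (1965), 257--261.

\bibitem{Muk} Mukai, Shigeru:
\emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves.}
Nagoya Math. J. 81 (1981), 153--175.

\bibitem{Mu1} Mumford, David:
\emph{On the equations defining abelian varieties. I.}
Invent. Math. 1 (1966), 287--354.

\bibitem{Mu2} Mumford, David:
\emph{Prym varieties. I.}
Contributions to analysis, 325--350, Academic Press, New York, 1974.

\bibitem{NR} Nagaraj, D. S.; Ramanan, S.:
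\emph{Polarisations of type $(1,2,\dots,2)$ on abelian varieties.}
Duke Math. J. 80 (1995), 157--194.

\bibitem{NO} Naranjo, Juan Carlos; Ortega, Angela:
\emph{Global Prym--Torelli for double coverings ramified in at least six points.}
J. Algebraic Geom. 31 (2022), 387--396. arXiv:2005.11108.

\bibitem{R} Raynaud, Michel:
\emph{Sections des fibr\'es vectoriels sur une courbe.}
Bull. Soc. Math. France 110 (1982), 103--125.

\bibitem{S} Shatsila, Anatoli:
\emph{Theta-duality and Prym--Torelli for cyclic covers of hyperelliptic curves.}
Preprint arXiv:2609.14135.

\bibitem{P1}
\emph{Cyclic triple covers of elliptic curves and a Hermitian modular fourfold I: the Prym map.}
Preprint arXiv:2612.10122.

\bibitem{P2}
\emph{Stable rank three vector bundles without theta divisors over bielliptic curves.}
Preprint arXiv:1411.5353.

\end{thebibliography}

\end{document}
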